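\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\LL}{\mathbb L}
\newcommand{\CL}{\mathcal L}
\newcommand{\CV}{\mathcal V}
\newcommand{\CB}{\mathcal B}
\newcommand{\sR}{\mathsf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{The photon of the two-dimensional Abelian Higgs model\\ is massive at all couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

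\begin{document}
\maketitle

\begin{abstract}
We study the renormalized $U(1)$ Higgs model in two dimensions with an arbitrary non-zero charge and an arbitrary polynomial potential. We prove that correlations of the curvature decay exponentially, uniformly in the lattice spacing and the volume. It follows that every continuum limit on the plane has a mass gap in the sector that is odd under charge conjugation, and we show that this sector is non-trivial. No expansion is used. We condition on the modulus of the scalar field, prove that the sign clusters of the dual electric field carry a definite amount of field per unit length uniformly in the cutoff, and show that the Maxwell term cannot accommodate a long cluster of this kind.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Abelian Higgs model, or scalar QED, couples a vector field $A$ on $\R^2$ to a complex field $\Phi$ through the Hamiltonian
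\begin{equation}\label{e:formal}
\mathcal H(A,\Phi)=\int\Big(\frac12F_A^2+\sum_{j=1,2}|D_j^A\Phi|^2+|\Phi|^2+P(|\Phi|^2)\Big)\,d^2x\;.
\end{equation}
Here $F_A=\partial_1A_2-\partial_2A_1$ is the curvature, $D^A_j=\partial_j-i\lambda A_j$, the charge $\lambda$ is positive, and $P$ is a real polynomial of degree at least two with positive leading coefficient. The linear term of $P$ is arbitrary, so Mexican hat potentials are included. Shen \cite{Shen} constructed the Langevin dynamic of this model for short times (with a mass term as the only potential) from its lattice approximation. He pointed there to the Ginzburg--Landau potentials and to the Higgs mechanism, by which the gauge field should acquire a mass, as directions beyond the local theory. The measure $e^{-\mathcal H}\mathcal DA\,\mathcal D\Phi$ has by now been constructed in several ways. This article is about the mass.

The usual explanation is a linear computation. If $\Phi$ stays close to a circle of radius $v$ and its phase is gauged away, then $|D^A\Phi|^2$ becomes $\lambda^2v^2|A|^2$, and $F_A$ is the curvature of a massive Gaussian field. This picture needs a small parameter. In general $\Phi$ is a distribution with vortices on all scales, its bare mass diverges, and there is no vacuum value to expand around. Physicists nevertheless expect that in two dimensions the photon is massive for \emph{all} values of the couplings: the Higgs regime and the regime of confined heavy charges should be qualitatively alike (see \cite[Chapter~7]{Coleman}). The expectation is special to $\lambda>0$. For $\lambda=0$ and a deep potential one expects a Kosterlitz--Thouless phase with a massless current.

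We describe the idea of our proof first at a fixed lattice spacing. Conditionally on $|\Phi|$, the gauge field and the phase of $\Phi$ are dual to an integer valued function $h$ on the squares of the lattice, the electric field. The Maxwell term forces $h$ to fluctuate no more than a white noise:
\[
\E\, e^{\lambda h(f)}\le e^{\|f\|^2/2}\;.
\]
On the other hand $h$ splits into clusters whose signs are independent, and odd correlations are carried by these clusters. Since $|h|\ge1$ on a cluster, a long cluster is a trail along which $h$ has a definite bias. In two dimensions such a trail cannot be hidden in white noise, however small the bias is. Long clusters are therefore exponentially rare.

The main difficulty is the continuum limit. A cluster of width $\e$ carries only a bias $\e$ per unit length, and it could transmit a sign over a long distance while being invisible to every test function. We have to exclude such clusters, in the environment $|\Phi|$, which is degenerate on all scales. We do this with two estimates on the conditioned field. The first says that the average of $h$ along \emph{any} curve is close to its average over a thin neighborhood of the curve. It comes from an inequality of Regev and Stephens-Davidowitz, which bounds a conditional variance by a conditional Laplace transform, so that the environment can be averaged out with determinants. The second says that $h$ can be shifted by an integer in any box at a bounded cost. It comes from the fact that the loop soup of a complex free field is supercritical.

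\subsection*{Main results}

Let $\mu_{\e,L}$ be the gauge invariant discretization of the model on the torus of side $L$ with mesh $\e$, with Wick ordered potential and with the mass renormalization $\frac{\lambda^2}{2\pi}\log\e^{-1}$. It is defined in Section~\ref{sec:lattice}. Here $\e^{-1}$ and $L\ge16$ are powers of two. We write $F(f)$ for the curvature tested against $f$, and $\|f\|$ for the $L^2$ norm.

\begin{theorem}\label{theo:main}
For every $\lambda>0$ and every $P$ as above there are $m,C,\e_0>0$ such that the following holds for all $\e\le\e_0$ and all $L$. Let $f,g$ be real square integrable functions whose supports are at distance $d\ge1$, with $f$ supported in a ball of radius $\varrho\ge1$. Then
\begin{equation}\label{e:main1}
\big|\E_{\mu_{\e,L}}[F(f)F(g)]\big|\le C\varrho\,\|f\|\,\|g\|\,e^{-md}\;.
\end{equation}
Moreover, for every function $\Psi$ of the field $|\Phi|$ with $|\Psi|\le1$,
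\begin{equation}\label{e:main2}
\big|\E_{\mu_{\e,L}}[\Psi\,\sin F(f)\,\sin F(g)]\big|\le C\varrho\,e^{2\|f\|^2+2\|g\|^2}e^{-md}\;.
\end{equation}
\end{theorem}

Taking for $f,g$ multiples of indicator functions, \eqref{e:main2} covers the imaginary parts of Wilson loops. Charge conjugation $(A,\Phi)\mapsto(-A,\bar\Phi)$ changes the sign of $F$ and fixes $|\Phi|$. The photon belongs to the sector that is odd under this symmetry, and the theorem gives a gap on the whole of that sector.

\begin{theorem}\label{theo:gap}
The joint laws of the gauge invariant fields $F$ and $\Wick{|\Phi|^{2n}}$, $n\ge1$, are tight in $\mathcal S'(\R^2)$. Every limit point as $\e\to0$ and $L\to\infty$ is translation invariant, reflection positive and invariant under charge conjugation. Let $H$ be its Osterwalder--Schrader Hamiltonian and $\mathfrak H_{\rm odd}$ the odd subspace of its Hilbert space. Then $\mathfrak H_{\rm odd}\neq\{0\}$ and
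\[
H\ge m>0\qquad\text{on }\mathfrak H_{\rm odd}\;.
\]
\end{theorem}

\begin{remark}
We make no claim about the even sector. A gap there should not hold at all couplings, since for suitable $P$ one expects critical points of Ising type in the field $|\Phi|^2$. The theorems apply at such points too, and at points of phase coexistence. We also do not prove that the limit point is unique or rotation invariant, and our constant $m$ is not explicit.
\end{remark}

We end this introduction with the earlier literature. Brydges, Fr\"ohlich and Seiler \cite{BFS} constructed the model on the plane and verified the Osterwalder--Schrader axioms other than clustering. Ba{\l}aban \cite{Balaban} and King \cite{King} obtained stability and continuum limits in two and three dimensions. On a fixed lattice, exponential clustering is known in regimes with a small parameter \cite{OS,BBIJ,CY}. Ba{\l}aban, Imbrie and Jaffe \cite{BIJ} developed a renormalization group program aimed at the Higgs mechanism in the continuum at weak coupling, and carried it as far as an effective unit lattice theory. Massive scaling limits are obtained in \cite{Chatterjee,RYZ}; these limits are Gaussian. Following \cite{Shen}, the dynamic was shown to be global in \cite{BC}, and the non-Abelian measure on the torus was constructed in \cite{BCHZ}. For the Abelian measure see also \cite{CC,BCCKM}, and \cite{He} for tightness in infinite volume. These works do not address decay of correlations. To our knowledge, a photon mass in the interacting continuum theory at arbitrary couplings has not been proved before.

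Our tools have several sources. The duality is classical \cite{ES}. Sign clusters of height functions and the FKG inequality for their absolute value were developed in \cite{BHM,LO,Lammers}. The inequality of \cite{RSD} and the representation of Bessel weights as Gaussian mixtures were applied to height functions in \cite{AHPS}, and monotonicity of variances by duality appears in \cite{EL}. The detection of a trail in planar white noise is studied in \cite{ACHZ,BP,CZ}, and our Lemma~\ref{lem:trail} is also related to the analysis of straight runs in \cite{AB}. The stability bound in Section~\ref{sec:renorm} is of the same type as those in \cite{BFS,Balaban}; we prove it in the form that we need.

Constants $c,C$ may depend on $\lambda$ and $P$, but never on $\e$ or $L$.

\section{Lattice gauge theory and the electric field}\label{sec:lattice}

\subsection{Lattice gauge theory}

Let $\T_L=(\R/L\Z)^2$, and let $\Lambda_\e,\mathcal E_\e,\mathcal P_\e$ be the vertices, edges and squares (plaquettes) of its lattice of mesh $\e$. For functions on vertices or plaquettes we set $\langle f,g\rangle=\e^2\sum\bar fg$, with norm $\|\cdot\|$, and we write $h(f)=\langle h,f\rangle$. Functions on plaquettes are regarded as piecewise constant. Testing them against $f\in L^2$ replaces $f$ by its averages over plaquettes, which does not increase $\|f\|$.

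A one-form is an antisymmetric function on directed edges. For one-forms we use lattice units: $j(a)=\sum_{e}j_ea_e$, summed over positively directed edges, and $|a|^2=\sum_ea_e^2$. The circulation of $a$ around a plaquette is $da(p)$, and $d^*$ is defined by $(d^*h)(a)=\sum_ph_p\,da(p)$. Thus $(d^*h)_e$ is the increment of $h$ across $e$.

A configuration consists of $\Phi\colon\Lambda_\e\to\mathbf C$, of $a=\e\lambda A\in[0,2\pi)^{\mathcal E_\e}$ and of $n\in\Z^{\mathcal P_\e}$. With $\mathbf e_j$ the lattice vectors of length $\e$, set
\[
F(p)=\frac{da(p)-2\pi n(p)}{\lambda\e^2}\;,\qquad
D^A_j\Phi(x)=\e^{-1}\big(e^{-ia(x,x+\mathbf e_j)}\Phi(x+\mathbf e_j)-\Phi(x)\big)\;.
\]
The measure $\mu_{\e,L}$ has density proportional to $e^{-\mathcal H^\e}$, where
\begin{equation}\label{e:Heps}
\begin{aligned}
\mathcal H^\e&=\tfrac12\|F\|^2+\sum_{j=1,2}\|D^A_j\Phi\|^2+\|\Phi\|^2+V\;,\\
V&=\e^2\sum_x\Big(\Wick{P(|\Phi|^2)}-C^{(\e)}\Wick{|\Phi|^2}\Big)(x)\;,\qquad C^{(\e)}=\frac{\lambda^2}{2\pi}\log\e^{-1}\;.
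\end{aligned}
\end{equation}
Wick ordering refers to the complex free field with covariance $(1-\Delta^\e)^{-1}$ on $\e\Z^2$. Up to the normalization of $\Phi$ and the potential, this is the discretization of \cite{Shen}, summed over all line bundles on the torus (the Villain form, at vacuum angle zero).

\subsection{Duality}

Write $r=|\Phi|$ and $J_e=2r(x)r(y)$ for $e=\{x,y\}$. For a real function $f$ on plaquettes, Poisson summation gives, up to a constant independent of $f$,
\begin{equation}\label{e:poisson}
\sum_{n}e^{-\frac12\|F\|^2+iF(f)}=\sum_{h\in\Z^{\mathcal P_\e}}e^{-\frac12\|\lambda h-f\|^2+i(d^*h)(a)}\;.
\end{equation}
We expand the hopping terms by $e^{J\cos\vartheta}=\sum_kI_k(J)e^{ik\vartheta}$, where $I_k$ is the modified Bessel function, and integrate over $a$. This leads to the probability measure
\begin{equation}\label{e:Pr}
\P_r(h)\;\propto\;e^{-\frac{\lambda^2}2\|h\|^2}\prod_eI_{(d^*h)_e}(J_e)\;,\qquad h\in\Z^{\mathcal P_\e}\;,
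\end{equation}
and to the identity
\begin{equation}\label{e:duality}
\E_{\mu_{\e,L}}\big[e^{iF(f)}\,\big|\,r\big]=e^{-\|f\|^2/2}\,\E_re^{\lambda h(f)}\;.
\end{equation}
The left side has modulus at most one. Hence, for every $r$ and $f$,
\begin{equation}\label{e:subgauss}
\E_re^{h(f)}\le e^{\|f\|^2/2\lambda^2}\;.
\end{equation}

We identify an edge $e$ with the pair of plaquettes $p,q$ that it separates. Given $h$, declare the edges \emph{open} independently, with probability
\[
\one_{h_ph_q>0}\Big(1-\frac{I_{h_p+h_q}(J_e)}{I_{h_p-h_q}(J_e)}\Big)\;.
\]
We call this percolation $\omega$ and keep the notation $\P_r$ for the law of $(h,\omega)$. A \emph{cluster} is a connected component of $\omega$ in the graph of plaquettes. We write $\P$ for the joint law of $(r,h,\omega)$ when $r$ is sampled from $\mu_{\e,L}$.

\subsection{The free field and its loops}

Let $\CL=1-\Delta^\e$ on $\T_L$ and $G=\CL^{-1}$, with kernel $G(x,y)$ with respect to $\e^2\sum$. Let $\P_0$ be the law of $(r,j)$, where $r$ is the modulus of the complex free field with covariance $G$ and, given $r$, the \emph{current} $j$ is a divergence free integer one-form with weight $\prod_eI_{j_e}(J_e)$. For a function $b$ on directed edges put
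\[
T_b\varphi(x)=\e^{-2}\sum_{y\sim x}b(x,y)\varphi(y)\;,\qquad\CL_a=\CL-T_{e^a-1}\;.
\]
Let $a$ be a real or imaginary one-form and $W$ a real function. Integrating $e^{-\langle\Phi,(\CL_a+W)\Phi\rangle}$ first over the phases shows that
\begin{equation}\label{e:det}
\E_0\Big[\E_0\big[e^{j(a)}\,\big|\,r\big]\,e^{-\langle W,r^2\rangle}\Big]=\frac{\det\CL}{\det(\CL_a+W)}
\end{equation}
whenever the Hermitian part of $\CL_a+W$ is positive definite. For imaginary $a$, the inner expectation is a ratio of two XY partition functions, so it lies in $[0,1]$.

Consider the Poisson soup of oriented loops of the walk generated by $\Delta^\e$, killed at rate one, at intensity one. Its occupation density and its net number of jumps across edges also have the transform \eqref{e:det}, so they have the law of $(r^2,j)$ \cite{LeJan}. The loops that stay in a subdomain represent in the same way the free field with Dirichlet conditions. We use two standard random walk bounds, uniform in $\e$ and $L\ge16$. First, the non-contractible loops have bounded total mass, also when weighted by the square of their homology class. Second, the signed area of a planar loop of duration $t$ has second moment $O(t^2)$.

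\section{Correlation inequalities}\label{sec:ineq}

The first lemma is stated in a form that covers all the boundary conditions used below. Let $I$ be a finite set. For each $i\in I$ let $w_i(k)$ be either $I_k(J_i)$ with $J_i\ge0$, or $e^{-s_ik^2}$ with $s_i>0$. For $S\subset\Z^I$ put $Z(S)=\sum_{k\in S}\prod_iw_i(k_i)$. For a subgroup $\LL\subset\Z^I$ let $\E_\LL$ be the expectation for the normalized weight on $\LL$. The measure \eqref{e:Pr} corresponds to $\LL=\{(d^*h,h)\}$.

\begin{lemma}\label{lem:ginibre}
Let $x\in\Z^I$ and $b\in\R^I$.
\begin{enumerate}
\item[(a)] $Z(x+\LL)/Z(\LL)$ is nondecreasing in $\LL$ and in each $J_i$.
\item[(b)] $\E_\LL(k\cdot b)^2$ is nondecreasing in $\LL$.
\item[(c)] $\E_\LL e^{k\cdot b}\ge\exp\big(\frac12\E_\LL(k\cdot b)^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b) we may assume that all weights are Bessel weights. Indeed $e^{-sk^2}$ is the limit of $(I_k(n/2s)/I_0(n/2s))^n$, which is the weight of $n$ coordinates constrained to be equal. Sums converge in this limit because the weights are log-concave in $k$. By Fourier inversion,
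\[
\frac{Z(x+\LL)}{Z(\LL)}=\langle\cos x\cdot\vartheta\rangle\;,\qquad
\E_\LL e^{ik\cdot b}=\frac{\int_{\LL^\perp}\exp\big(\sum_i J_i\cos(\vartheta_i+b_i)\big)d\vartheta}{\int_{\LL^\perp}\exp\big(\sum_i J_i\cos\vartheta_i\big)d\vartheta}\;,
\]
where $\LL^\perp\subset(\R/2\pi\Z)^I$ is the annihilator and $\langle\cdot\rangle$ refers to the weight in the denominator. Restriction to $\LL^\perp$ is the limit of couplings $K_y\cos y\cdot\vartheta$ with $K_y\to\infty$, where $y$ runs over generators of $\LL$. So enlarging $\LL$ amounts to adding ferromagnetic couplings.

Ginibre's inequality \cite{Ginibre} says that $\langle\cos x\cdot\vartheta\rangle$ is nondecreasing in all ferromagnetic couplings, which is (a). The inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP} says that inserting phases in ferromagnetic couplings can only decrease $\langle\cos y\cdot\vartheta\rangle$. The logarithmic derivative of the second ratio in $K_y$ is therefore nonpositive. So $\E_\LL e^{ik\cdot b}$ is nonincreasing in $\LL$. This passes to the Gaussian limit, and expanding at $b=0$ gives (b).

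For (c), suppose first that all weights are Gaussian, and let $\rho(S)$ be the Gaussian mass of a discrete set $S\subset\R^I$. The main inequality of \cite{RSD} is
\[
\rho(\LL+u)^2\rho(\LL+v)^2\le\rho(\LL)^2\rho(\LL+u+v)\rho(\LL+u-v)\;,\qquad u,v\in\R^I\;.
\]
Take $u=v$ and complete the square. This shows that $M(b)=\E_\LL e^{k\cdot b}$ satisfies $M(2b)\ge M(b)^4$. Thus $M(b)\ge M(2^{-n}b)^{4^n}$, and $n\to\infty$ gives (c). In general $I_k(J)/I_0(J)=\int e^{-tk^2/2}\eta_J(dt)$ for the Hartman--Watson probability measure $\eta_J$ \cite{HW}. Our measure is then a mixture of centered Gaussian measures on $\LL$, and (c) follows from Jensen's inequality.
\end{proof}

For disjoint sets of plaquettes $S_1,S_0$ define
\[
u[S_1,S_0](p)=\E_r\big[h_p\,\big|\,h=1\text{ on }S_1,\ h=0\text{ on }S_0\big]\;.
\]
This function plays the role of a harmonic measure.

\begin{lemma}\label{lem:fkg}
For every $r>0$ the following hold.
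\begin{enumerate}
\item[(a)] Given $(|h|,\omega)$, the signs of $h$ on the clusters where $h\ne0$ are independent and symmetric.
\item[(b)] Let $D$ be a set of plaquettes and $\gamma$ a path outside $D$ with at least one edge. Let $\mathcal A$ be an event determined by the edges with no endpoint in $D$, on which $\gamma$ is open. Then for $p\in D$,
\[
\E_r\big[\,|h_p|\one_{p\leftrightarrow\gamma}\,\big|\,\mathcal A\big]\ge u[\gamma,(D\cup\gamma)^c](p)\;.
\]
\item[(c)] $u[S_1,S_0]$ is nondecreasing in $S_1$ and nonincreasing in $S_0$. Moreover, $\E_r[h_ph_q]\ge\E_r[h_ph_q\,|\,h=0\text{ on }S_0]\ge0$.
\item[(d)] For $k\ge1$, $\ \E_r[h_p\,|\,h=k\text{ on }S_1,\ h=0\text{ on }S_0]\le k-1+u[S_1,S_0](p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace each edge $e$ of the graph of plaquettes by a path of $n$ edges. Give an increment along a new edge the weight $w(0)=1$, $w(\pm1)=J_e/2n$, and zero otherwise, and put no mass term on the new points. Call $e$ open if $h$ does not vanish on its path. By the reflection principle, the law of $(h,\omega)$ on the original graph converges to $\P_r$ as $n\to\infty$. Moments converge too, because of the Gaussian factor. So we prove (a)--(c) for this model, with $n$ so large that $w(1)^2\le1/2$ on all edges. The clusters are now the components of $\{h\ne0\}$, and (a) is clear.

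We allow more generally site weights that are an even function times $e^{b_xh_x}$ with $b_x\ge0$. A boundary value $+1$ is the limit $b_x\to\infty$ with $|h_x|=1$. Up to single site factors, the weight of $\chi=|h|$ is
\[
\prod_{xy}M(\chi_x,\chi_y)\sum_{\sigma\in\{\pm1\}^{\rm sites}}\prod_xe^{b_x\chi_x\sigma_x}\prod_{xy}\big(1+\one_{\chi_x\chi_y>0}\,\sigma_x\sigma_y\big)\;,
\]
where $M(k,l)=w(k-l)2^{-\one_{kl>0}}$. We check the FKG lattice condition. For the tridiagonal matrix $M$ it reduces to $M(k,k)M(k+1,k+1)\ge M(k,k+1)^2$, which holds since $w(1)^2\le1/2$. By Griffiths' inequalities, the logarithm of the sum over $\sigma$ is increasing and supermodular in the fields $b_x\chi_x$ and the set of bonds. The bond set of $\chi\wedge\chi'$ is the intersection of the two bond sets, and that of $\chi\vee\chi'$ contains their union. So the lattice condition holds. Consequently the conditional law of $\chi$, given its values on any set, is stochastically increasing in those values.

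For (b), condition on $\chi$ at all points except those of $D$ and the interior points of edges with an endpoint in $D$. On $\mathcal A$ these values are at least one on the subdivided path $\gamma$. The observable is increasing in $\chi$, so we may lower the values to one on that path and zero elsewhere. By sign symmetry the resulting expectation is $u[\gamma,(D\cup\gamma)^c](p)$.

For (c), the conditional expectations of $h_p$ and of $h_ph_q$ given $\chi$ are nonnegative and increasing in $\chi$. Their means thus decrease when $S_0$ grows. The field $1-h$ vanishes on $S_1$, equals one on $S_0$, and has site weights of the allowed form with $b_p=\lambda^2\e^2$. Its mean thus decreases when $S_1$ grows.

For (d), the field $h-(k-1)$ equals $1$ on $S_1$ and $1-k\le0$ on $S_0$. Its weight is \eqref{e:Pr} with an additional nonpositive external field. Since $I_k(J)$ is log-concave in $k$, the ordinary FKG inequality for $h$ applies and gives the claim.
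\end{proof}

\section{Renormalization and stability}\label{sec:renorm}

The goal of this section is Proposition~\ref{prop:transfer}, which reduces the control of $r$ in a large volume to estimates for the free field on one torus. Unless another torus is indicated, $\P_0$ refers from now on to $\T_{16}$. We put $R(x)=r(x)^2-G(x,x)$ and write $\|\cdot\|_p$ for Schatten norms of operators.

\subsection{Determinants}

With $K=G^{1/2}(\CL_a-\CL+W)G^{1/2}$, the identity \eqref{e:det} gives
\begin{equation}\label{e:detbound}
\log\E_0\Big[\E_0\big[e^{j(a)}\,\big|\,r\big]e^{-\langle W,R\rangle}\Big]\le\Tr GW-\Tr K+\tfrac12\Tr K^2+C\|K\|_p^p
\end{equation}
for $2\le p\le3$, provided that the Hermitian part of $K$ is at least $-1/2$. Indeed $\log|1+z|\ge\operatorname{Re}(z-z^2/2)-C|z|^p$ when $\operatorname{Re}z\ge-1/2$, and the eigenvalues of $K$ satisfy $\sum|z|^p\le\|K\|_p^p$ by Weyl's inequality \cite{SimonTrace}. Expanding \eqref{e:det} to second order gives the variance of the current,
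\begin{equation}\label{e:Sigma}
\Sigma(b):=\E_0\,j(b)^2=\Tr GT_{b^2}+\Tr(GT_b)^2\;.
\end{equation}
Both terms diverge logarithmically. Their cancellation is the static form of the Ward identity in \cite{Shen}.

\begin{lemma}\label{lem:ward}
Let $k\ge1$. If a real one-form satisfies $|b|\le\theta$ and $|b(\cdot+z)-b|^2\le\theta^2\,2^k|z|$ for all lattice vectors $z$, then $\Sigma(b)\le Ck^2\theta^2$.
\end{lemma}

\begin{proof}
It suffices to treat $b$ supported on horizontal edges. Let $\Pi(z)$ be the covariance of $j$ on two horizontal edges that differ by $z$. Then
\[
\Sigma(b)=|b|^2\sum_z\Pi(z)-\frac12\sum_{z\ne0}\Pi(z)\,|b(\cdot+z)-b|^2\;.
\]
The sum $\sum_z\Pi(z)$ is the variance of the total horizontal winding of the loops around the torus, so it is bounded. For $z\ne0$, \eqref{e:Sigma} gives $\Pi(z)=2\big(G(z+\mathbf e_1)G(z-\mathbf e_1)-G(z)^2\big)$. The usual bounds on first and second differences of $G$ yield $|\Pi(z)|\le C\e^2|z|^{-2}(1+|\log|z||)$. Summing this against $\theta^2\min(4,2^k|z|)$ proves the lemma.
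\end{proof}

\subsection{Stability on a fixed torus}

Let $h^\circ$ be the function on plaquettes with mean zero such that $d^*h^\circ$ is the orthogonal projection of $j$ onto the range of $d^*$. Put
\[
E_*=\E_0\Big[V+\frac{\lambda^2}2\|h^\circ\|^2\Big]\;,\qquad\CV=V+\frac{\lambda^2}2\|h^\circ\|^2-E_*\;.
\]

\begin{proposition}\label{prop:stable}
One has $\E_0e^{-2\CV}\le C$ and $\E_0|\CV|\le C$.
\end{proposition}

\begin{proof}
The second bound follows from the first, since $\E_0\CV=0$.

Split the non-zero lattice momenta into the shells $|q|_\infty\le2$ for $k=1$ and $2^{k-1}<|q|_\infty\le2^k$ for $k\ge2$. Let $h^\circ=\sum_kh_k$ be the corresponding decomposition. Let $c_k$ be $16^{-2}$ times the trace of $(-\Delta^\e)^{-1}$ on shell $k$. Then $c_k\le C$ and $\lambda^2\sum_kc_k=C^{(\e)}+O(1)$. With $X=\langle1,R\rangle$, put
\[
U_k=\frac{\lambda^2}2\big(\|h_k\|^2-\E_0\|h_k\|^2\big)-\lambda^2c_kX\;.
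\]
Fix a non-empty shell, and set $\delta=2^{-k}$ and $t=\delta^{-1/30}$. Note that $\e\le C\delta$. We claim that for large $k$,
\begin{equation}\label{e:onescale}
\E_0\big[e^{-tU_k}\one_{X\le t}\big]\le3\;.
\end{equation}

Let $\xi$ be an independent white noise projected onto the shell. Let $\alpha$ be the one-form in the range of $d^*$ with $d\alpha=\e\xi$, and put $b=\lambda\sqrt t\,\e\alpha$. Then $\alpha$ is divergence free, $\E\alpha_e^2=c_k/2$, and
\[
e^{-t\lambda^2\|h_k\|^2/2}=\E_\xi e^{ij(b)}\;.
\]
By Lemma~\ref{lem:ward}, $\Sigma(\e\alpha)$ is a quadratic form in $\xi$ of norm $O(k^2\delta^2)$ and rank $O(\delta^{-2})$. Its mean, which is $\E_0\|h_k\|^2$, is therefore $O(k^2)$, and its standard deviation is $O(k^2\delta)$. Let $\beta=\e^2(\alpha^2-c_k/2)$. The covariance of $\alpha$ is bounded and has $L^2$ norm $O(\delta)$, while $G$ is bounded in $L^4$. So Wick's rule and Cauchy--Schwarz give $\E_\xi\|G^{1/2}T_\beta G^{1/2}\|_2^2\le C\delta$. By Gaussian concentration and hypercontractivity, the event
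\begin{equation}\label{e:goodxi}
\sup|\alpha|\le\delta^{-1/20}\;,\quad\|G^{1/2}T_\beta G^{1/2}\|_2\le\delta^{1/4}\;,\quad\big|\Sigma(\e\alpha)-\E_0\|h_k\|^2\big|\le\delta^{1/4}
\end{equation}
fails with probability at most $Ce^{-c\delta^{-1/10}}$. Its complement thus contributes at most $Ce^{Ct^2+Ctk^2-c\delta^{-1/10}}\le1$ to \eqref{e:onescale}.

On the event \eqref{e:goodxi} we drop $\one_{X\le t}$, which is allowed because $\E_0[e^{ij(b)}|r]\ge0$. We then use \eqref{e:detbound} with $a=ib$, $W=-t\lambda^2c_k$ and $p=3$. Write $K=K_1+K_2+K_3$, where
\[
K_1=-iG^{1/2}T_bG^{1/2}\;,\qquad K_2=G^{1/2}\big(\tfrac12T_{b^2}+W\big)G^{1/2}\;,
\]
and $K_3$ contains the terms of order at least three in $b$. All three are small as $k\to\infty$, uniformly in $\e$, for the following reasons.

Since $b$ is divergence free, $T_b\varphi(x)=\e^{-2}\sum_yb(x,y)(\varphi(y)-\varphi(x))$. So the operator norm of $T_bG^{1/2}$ is at most $C\sqrt t\sup|\alpha|$. If $\pi$ projects onto momenta $|q|_\infty\le2^{k-2}$, then $\pi K_1\pi=0$ and $\|(1-\pi)G^{1/2}\|_3\le C\delta^{1/3}$. As $K_1$ is Hermitian, we get $\|K_1\|_3\le C\sqrt t\,\delta^{1/3-1/20}$. Next,
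\[
\tfrac12T_{b^2}+W=t\lambda^2\big(\tfrac12T_\beta+\tfrac14c_k\e^2\Delta^\e\big)\;,
\]
so $\|K_2\|_2\le Ct(\delta^{1/4}+\e)$. Finally $\|K_3\|_1\le C\e^{-2}\sup|b|^3\Tr G\le Ct^{3/2}\delta^{-3/20}\e\log\e^{-1}$.

By antisymmetry $\Tr K_1=\Tr K_1K_2=0$. The right side of \eqref{e:detbound} is therefore
\[
-\tfrac12\Sigma(b)+o(1)=-\tfrac12t\lambda^2\E_0\|h_k\|^2+o(1)\;,
\]
and \eqref{e:onescale} follows.

Since $X$ has exponential tails, \eqref{e:onescale} gives $\P_0(U_k\le-k^{-2})\le C\exp(-c2^{k/30}k^{-2})$. For the low shells we have the deterministic bound
\[
\sum_{k\le n}U_k\ge-Cn^3-Cn|X|\ge-C'n^3-|X|^{3/2}\;.
\]
Hence $Y=\sum_kU_k+|X|^{3/2}$ satisfies $\P_0(Y<-C'n^3-2)\le C\exp(-c2^{n/40})$, and $e^{-Y}$ is bounded in every $L^p$.

The remainder $\CV-Y$ equals $\e^2\sum\Wick{P(|\Phi|^2)}+O(1)X-|X|^{3/2}+O(1)$. For any $\eta>0$ it is bounded below by $\e^2\sum\Wick{P(|\Phi|^2)}-\eta X^2-C_\eta$. If $\eta$ is small, the version of this polynomial with momentum cutoff $\kappa$ is bounded below by $-C(\log\kappa)^C$, because $\deg P\ge2$. It differs from the polynomial itself by $O(\kappa^{-c})$ in $L^2$. Nelson's estimate \cite[Chapter~V]{SimonPphi} then shows that $e^{-(\CV-Y)}$ is bounded in every $L^p$, and H\"older's inequality completes the proof.
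\end{proof}

\subsection{Large volumes}

For $z\in\Z^2$ let $\Omega_z=z+[-4,4]^2$ and $B_z=z+[-2,2]^2$.

\begin{proposition}\label{prop:transfer}
There is $C$ with the following property. Let $\CB$ be an event determined by $r$ on $\Omega_0$ and invariant under the symmetries of this square, and let $\CB_z$ be its translate. If $S\subset\T_L\cap\Z^2$ lies in one coset of $8\Z^2$, then
\[
\P\Big(\bigcap_{z\in S}\CB_z\Big)\le\big(C\,\P_0(\CB)^{1/8}\big)^{|S|}\;.
\]
\end{proposition}

\begin{proof}
Let $Z_L$ be the partition function, with the plaquette weights normalized as on the right side of \eqref{e:poisson} and with normalized Haar measure for $a$. Then
\begin{equation}\label{e:ZL}
Z_L=Z^0_L\;\E_0^{\T_L}\Big[e^{-V}\sum_{h\,:\,d^*h=j}e^{-\lambda^2\|h\|^2/2}\Big]\;,
\end{equation}
where $Z^0_L$ is the partition function of the free field. In the loop expansion of $\log Z_L^0$ the contractible loops contribute an exact multiple of $L^2$. Hence $Z^0_L=(Z^0_{16})^{L^2/256}e^{O(L^2)}$.

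Let $Z_L(\CB)$ be the partition function restricted to the event that $\CB_z$ occurs for all $z$ in the coset. The measure $\mu_{\e,L}$ is reflection positive across lattice lines, by symmetry and the Markov property. The chessboard estimate \cite{FILS} thus bounds our probability by $(Z_L(\CB)/Z_L)^{64|S|/L^2}$.

The transfer operator $M$ of a strip of width $8$, with the indicators of the $\CB_z$ included, is symmetric. So $\Tr M^{2n}\le(\Tr M^2)^n$. Using this in both directions, and then \eqref{e:ZL} and Proposition~\ref{prop:stable},
\[
Z_L(\CB)\le Z_{16}(\CB)^{L^2/256}\le\big(CZ^0_{16}\,e^{-E_*}\,\P_0(\CB)^{1/2}\big)^{L^2/256}\;.
\]
It remains to show that
\begin{equation}\label{e:lower}
Z_L\ge Z^0_L\exp\big(-L^2E_*/256-CL^2\big)\;.
\end{equation}

Condition the soup on $\T_L$ to contain only contractible loops, an event whose probability is bounded below. Denote the conditional expectation by $\E^c_L$. Let $h$ be the sum of the winding number functions of the loops, lifted to the plane and then periodized. Then $d^*h=j$, and Jensen's inequality gives
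\[
Z_L\ge cZ_L^0\exp\big(-\E^c_LV-\tfrac{\lambda^2}2\E^c_L\|h\|^2\big)\;.
\]
Contractible loops have the same mean occupation density as planar loops, so $\E^c_L\Wick{|\Phi|^2}=0$. The counterterm thus drops out, and $|\E_L^cV|\le CL^2$ by Cauchy--Schwarz.

Let $\Gamma_0(x)$ be the covariance of the total winding field of the planar soup. Then $\E^c_L\|h\|^2=L^2\sum_{n\in\Z^2}\Gamma_0(nL)$. We have $\Gamma_0\ge0$: it is the limit of the same covariance for the soup in large boxes, where the winding field is centered and satisfies the FKG inequality conditionally on $r$. As $16$ divides $L$, it follows that
\[
\E^c_L\|h\|^2\le(L^2/256)\,\E^c_{16}\|h\|^2\;.
\]
On $\T_{16}$ we have $\|h\|^2=\|h^\circ\|^2+h(1)^2/256$, and $h(1)$ is the total signed area, which has bounded second moment. Therefore
\[
\tfrac{\lambda^2}2\E^c_{16}\|h\|^2\le E_*+\E^c_{16}\CV-\E^c_{16}V+C\le E_*+C\;,
\]
by Proposition~\ref{prop:stable}. This proves \eqref{e:lower}.
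\end{proof}

\section{Bounds on the conditioned field}\label{sec:bounds}

Let $\P_r^z$ be $\P_r$ conditioned on $h=0$ outside $\Omega_z$. It depends only on $r$ in $\Omega_z$, and not on $L$. Define
\[
Q_z(f)=\E^z_r\,h(f)^2\;,\qquad
\kappa_z=\frac{\P^z_r(h\text{ is a non-zero constant on }B_z)}{\P^z_r(h=0\text{ on }B_z)}\;.
\]
We prove an upper bound on $Q_0$ and a lower bound on $\kappa_0$, each valid with high probability under $\P_0$.

\subsection{Averages along curves}

For a dyadic square $\Delta$ of side at least $\e$, let $\upsilon_\Delta$ be the uniform probability density on $\Delta$. A \emph{dipole of generation $k$} is a function $\upsilon_\Delta-\upsilon_{\Delta'}$, where $\Delta,\Delta'$ are dyadic squares of side $2^{-k}\ge\e$ with a common side. Let $\mathcal U_z(k_0)$ be the event that
\begin{equation}\label{e:U}
Q_z\Big(\sum_{\psi\in S}\psi\Big)\le2^{7k/4}
\end{equation}
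for every $k\ge k_0$ and every set $S$ of at most $2^k$ dipoles of generation $k$ supported in $\Omega_z$. What matters is that the exponent is less than $2$, and that $S$ may be chosen after $r$ is known.

\begin{proposition}\label{prop:upper}
As $k_0\to\infty$, $\P_0(\mathcal U_0(k_0))\to1$ uniformly in $\e$.
\end{proposition}

\begin{proof}
Fix a large $k$ and a set $S$. Put $M=2^k=\delta^{-1}$ and $\tau=M^{-1/4}$. For a dipole $\psi$, transporting $\Delta$ onto $\Delta'$ along parallel rows gives a one-form $a_\psi$ with $h(\psi)=(d^*h)(a_\psi)$. It is supported in $\Delta\cup\Delta'$, where it is a tent function of height $\e/\delta$ in the direction of transport. Let
\[
a=\tau\sum_{\psi\in S}a_\psi\;,\qquad s=\sinh a\;,\qquad W=C_1\tau^2\delta^{-2}\sum_{\psi\in S}\one_{\operatorname{supp}\psi}\;,
\]
where the supports are closed. They have bounded overlap, so for a large enough constant $C_1$ we have $-W\le T_{\cosh a-1}\le W$.

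We apply \eqref{e:detbound} with $p=2.1$. Here $K=K_1+K_2$, where $K_1=-G^{1/2}T_sG^{1/2}$ is antisymmetric and $K_2=G^{1/2}(W-T_{\cosh a-1})G^{1/2}\ge0$. Since $\cosh a-1\le s^2/2$ and $G(x,y)\ge0$, the right side of \eqref{e:detbound} is at most
\begin{equation}\label{e:threeterms}
\tfrac12\Sigma(s)+\tfrac12\|K_2\|_2^2+C\|K_2\|_2^p+C\|K_1\|_p^p\;.
\end{equation}

We have $|a_\psi|\le C$ and $|a_\psi(\cdot+z)-a_\psi|^2\le C|z|/\delta$. So Lemma~\ref{lem:ward} gives $\Sigma(s)\le Ck^2\tau^2M$. Next, $0\le K_2\le2G^{1/2}WG^{1/2}$ and $\|G^{1/2}\one_{\operatorname{supp}\psi}G^{1/2}\|_2\le Ck\delta^2$. Hence $\|K_2\|_2\le Ck\tau^2M=CkM^{1/2}$. For $K_1$, write
\[
\langle\varphi',T_s\varphi\rangle=\sum_{e=(x,y)}s_e\Big(\bar\varphi'(x)\big(\varphi(y)-\varphi(x)\big)-\big(\bar\varphi'(y)-\bar\varphi'(x)\big)\varphi(x)\Big)\;.
\]
Thus $K_1$ is a sum of terms $G^{1/2}(s/\e)\nabla^\e G^{1/2}$ and their adjoints, with signs. The operator $\nabla^\e G^{1/2}$ is bounded, and the symbol of $G^{1/2}$ is bounded in $\ell^p$. The Kato--Seiler--Simon inequality $\|f(-i\nabla)g(x)\|_p\le C\|f\|_{\ell^p}\|g\|_{L^p}$ (see \cite[Chapter~4]{SimonTrace}) gives
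\[
\|K_1\|_p^p\le C\|s/\e\|_{L^p}^p\le CM\delta^2(\tau/\delta)^p\le CM\;.
\]
Altogether \eqref{e:threeterms} is at most $M^{1.1}$ for large $k$.

Now let $Q=Q_0(\sum_{\psi\in S}\psi)$. The subgroup that defines $\P^0_r$ is contained in the product of the group of divergence free currents with $\Z^{\mathcal P_\e}$. So Lemma~\ref{lem:ginibre}(b) gives $\tau^2Q\le\E_0[j(a)^2|r]$. Lemma~\ref{lem:ginibre}(c) then gives $e^{\tau^2Q/2}\le\E_0[e^{j(a)}|r]$. Hence
\[
\E_0\exp\big(\tfrac12\tau^2Q-\langle W,R\rangle\big)\le\exp(M^{1.1})\;.
\]
There are at most $e^{CkM}$ sets $S$. Outside an event of probability $e^{-M}$, all of them therefore satisfy $\frac12\tau^2Q\le\langle W,R\rangle+2M^{1.1}$.

Each of the $O(M^2)$ variables $\delta^{-2}\langle\one_{\operatorname{supp}\psi},R\rangle$ lies in the second chaos and has $L^2$ norm $O(k)$. Outside an event of probability $CM^2e^{-cM^{1/2}/k}$ they are all at most $M^{1/2}$, and then $\langle W,R\rangle\le CM$ for every $S$. We obtain $Q\le CM^{1.6}\le M^{7/4}$. The exceptional probabilities are summable in $k$.
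\end{proof}

\subsection{Shifting the field in a box}

\begin{proposition}\label{prop:lower}
For every $\vartheta>0$ there is $\kappa>0$ such that $\P_0(\kappa_0<\kappa)\le\vartheta$ for all sufficiently small $\e$.
\end{proposition}

\begin{proof}
Let $\mathbb A$ be the open annulus between $B_0$ and $\partial\Omega_0$. Let $\tilde r^2$ and $\tilde h$ be the occupation density and the total winding field of the loops that stay in $\mathbb A$. The field $\tilde h$ vanishes outside $\Omega_0$ and has a constant value $\zeta$ on $B_0$. Given $\tilde r$, its weight is \eqref{e:Pr} without the Gaussian factor. We say that a nonnegative random variable is \emph{nondegenerate} if it has the property claimed for $\kappa_0$.

\smallskip
\emph{Step 1: $\P_0(\zeta\ne0\,|\,\tilde r)$ is nondegenerate.}
Write the Dirichlet free field in $\mathbb A$ as $\Phi_1+i\Phi_2=\tilde re^{i\theta}$. Given $|\Phi_1|$ and $|\Phi_2|$, the signs of $\Phi_1$ and $\Phi_2$ are two independent Ising models. Let $\omega_1,\omega_2$ be their Fortuin--Kasteleyn representations, which live on the original lattice.

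The quantity $\E_0[(-1)^\zeta|\tilde r]$ is the factor by which the XY partition function changes when the couplings are negated along a cut of the annulus. In the Fortuin--Kasteleyn representation, this factor is the probability that neither $\omega_1$ nor $\omega_2$ contains a closed path of odd winding number. Hence
\begin{equation}\label{e:twist}
\P_0(\zeta\ne0\,|\,\tilde r)\ge\tfrac12\,\mathrm{Prob}\big(\omega_2\text{ contains a closed path of winding number one}\,\big|\,\tilde r\big)\;.
\end{equation}

Given $\tilde r$, the percolation $\omega_2$ is positively associated, as observed by Chayes \cite{Chayes}. Indeed, the density of $(|\sin\theta_x|)_x$ with respect to a product measure is a product of two Ising partition functions, with couplings $J|\sin\theta_x\sin\theta_y|$ and $J|\cos\theta_x\cos\theta_y|$. Each is log-supermodular by Griffiths' inequalities. Given this field, $\omega_2$ is positively associated and is stochastically increasing in it.

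Split the soup into two independent soups of intensity $1/2$. By Lupu's coupling \cite{Lupu}, the $i$-th soup can be realized with occupation density $\Phi_i^2$ and with all its loops contained in $\omega_i$.

Call a finite family of closed curves $(\mathsf c_i)$, together with a number $\delta>0$, a \emph{necklace} if the following holds: whenever $\mathsf c_i'$ are curves within uniform distance $\delta$ of $\mathsf c_i$ up to reparametrization, their union lies in $\mathbb A$ and contains a closed curve of winding number one. A soup \emph{follows} the necklace if for each $i$ it contains a loop at distance less than $\delta$ from $\mathsf c_i$.

We claim that the limiting Brownian soup almost surely follows some necklace. By Sheffield and Werner \cite{SW}, a Brownian soup of intensity greater than $1/2$ in a bounded simply connected domain is almost surely a single cluster: any two loops are joined by a finite chain of intersecting loops. (See \cite{BCL} for this normalization of the intensity.) The same is true of its loops of duration at most $1/10$, because the longer loops are independent of these and are absent with positive probability. Our killed soup contains such a soup of short loops with intensity $e^{-1/10}>1/2$. Cover $\mathbb A$ by its four maximal open rectangles. Choose a short loop in each corner, and join consecutive ones by chains inside the rectangles. Intersecting Brownian loops almost surely have no touchings, so they still intersect after small uniform perturbations \cite{BCL}. The chosen loops therefore form a necklace, which proves the claim.

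Fix $\vartheta>0$. By separability there are deterministic necklaces $\mathcal N_1,\dots,\mathcal N_K$, each with at most $n$ curves, such that the Brownian soup follows one of them with probability greater than $1-\vartheta/2$. This is an open condition on finitely many macroscopic loops. By the convergence of random walk loops to Brownian loops \cite{LTF}, the same bound holds on the lattice for small $\e$. So, outside a set of $\tilde r$ of probability $\vartheta$, one of these necklaces is followed with conditional probability at least $1/2K$. By the symmetry between the two soups, each of its curves is then approximated by a path in $\omega_2$ with conditional probability at least $1/4K$. These events are increasing. Positive association and \eqref{e:twist} give $\P_0(\zeta\ne0|\tilde r)\ge\frac12(4K)^{-n}$.

\smallskip
\emph{Step 2: the Gaussian factor.}
Since $r\ge\tilde r$, Lemma~\ref{lem:ginibre}(a) gives
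\[
\kappa_0(r)\ge\kappa_0(\tilde r)\ge\frac{\E_0[\one_{\zeta\ne0}\,e^{-\lambda^2\|\tilde h\|^2/2}\,|\,\tilde r]}{\E_0[e^{-\lambda^2\|\tilde h\|^2/2}\,|\,\tilde r]}\;.
\]
Let $\mathcal F$ be generated by $\tilde r$ and by the loops that do not stay in $\mathbb A$. Let $\CV'$ be the value of $\CV$ after all loops in $\mathbb A$ are reversed; it has the same law as $\CV$. Put
\[
\mathcal W=\tfrac12(\CV+\CV')+\lambda^2\tilde h(1)^2/512\;.
\]
The cross terms between the two families of loops cancel, so $\mathcal W-\lambda^2\|\tilde h\|^2/2$ is $\mathcal F$-measurable. For every $T$ we thus have
\[
\kappa_0(r)\ge\frac{\E_0[\one_{\zeta\ne0}e^{-\mathcal W}|\mathcal F]}{\E_0[e^{-\mathcal W}|\mathcal F]}\ge e^{-T}\,\frac{\P_0(\zeta\ne0|\tilde r)-\P_0(\mathcal W>T|\mathcal F)}{\E_0[e^{-\mathcal W}|\mathcal F]}\;.
\]
By Proposition~\ref{prop:stable} and the bound on signed areas, $\E_0e^{-\mathcal W}\le C$ and $\E_0|\mathcal W|\le C$. Step~1 and Markov's inequality, with $T$ large, show that $\kappa_0$ is nondegenerate.
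\end{proof}

\section{Decay of correlations}\label{sec:decay}

We now fix the parameters. First choose $\vartheta$ so small that $C(2\vartheta)^{1/8}\le100^{-128}$, where $C$ is the constant of Proposition~\ref{prop:transfer}. Then take $\kappa$ from Proposition~\ref{prop:lower} and put $c_0=\kappa/(1+\kappa)$. Finally choose $k_0\ge3$ so large that $\P_0(\mathcal U_0(k_0))\ge1-\vartheta$ and that \eqref{e:small} below holds, and put $w=2^{-k_0}$. We take $\e_0\le w$ small enough for Proposition~\ref{prop:lower}.

Call $z\in\Z^2$ \emph{good} if $\kappa_z\ge\kappa$ and $\mathcal U_z(k_0)$ occurs, and \emph{bad} otherwise. Among $n/2$ points at least $n/128$ lie in one coset of $8\Z^2$. By Proposition~\ref{prop:transfer},
\begin{equation}\label{e:peierls}
\P(\text{a given set of at least $n/2$ points is entirely bad})\le100^{-n}\;.
\end{equation}

We will use \eqref{e:U} in the following form. Suppose that $t_\psi\ge0$, $\sum t_\psi\le T$ and $\max t_\psi\le T2^{-k}$, where $\psi$ ranges over dipoles of generation $k\ge k_0$ in $\Omega_z$. Then $(t_\psi)$ is a convex combination of vectors $T2^{-k}\one_S$ with $|S|\le2^k$. Since $Q_z^{1/2}$ is a seminorm, for good $z$ we get
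\begin{equation}\label{e:convex}
Q_z\Big(\sum t_\psi\psi\Big)^{1/2}\le T\,2^{-k/8}\;.
\end{equation}
Let $\sigma$ be a probability density on the plaquettes of $\Omega_z$ that gives mass at most $T2^{-k}$ to each dyadic square of side $2^{-k}\in[\e,w]$, where $T\ge1$. Let $\sigma_k$ be its average over the squares of side $2^{-k}$. Then $\sigma_{k+1}-\sigma_k$ is a combination of dipoles of generation $k+1$ to which \eqref{e:convex} applies with constant $CT$. Summing over $k$ gives
\begin{equation}\label{e:frostman}
Q_z(\sigma-\sigma_{k_0})^{1/2}\le CT\,w^{1/8}\;,
\end{equation}
with an absolute constant $C$.

\subsection{Clusters carry electric field}

Let $\ell\ge20$ be an integer with $8\ell\le L$, and let
\[
\sR'=[0,\ell]\times[-2\ell,2\ell]\;,\qquad\sR=[0,\ell]\times[-3\ell,3\ell]\;.
\]
A \emph{crossing} is a self-avoiding path of plaquettes in $\sR'$ from the leftmost to the rightmost column, which meets these columns only at its ends. If there is an open crossing, let $\Gamma$ be the lowest one, and define
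\[
\nu(g)=\e^2\sum_{p\leftrightarrow\Gamma}|h_p|\,g(p)\;.
\]
The next proposition is the uniform substitute for the bound $|h|\ge1$.

\begin{proposition}\label{prop:mass}
For each crossing $\gamma$ there is a self-avoiding nearest neighbor path $z_1,\dots,z_n$ in $\Z^2\cap\sR$, with $n\ge\ell/2$, such that for every $r$ and every $i$ for which $z_i$ is good,
\[
\E_r\big[\nu(\one_{B_{z_i}})\,\big|\,\Gamma=\gamma\big]\ge\eta:=w/8\;.
\]
\end{proposition}

\begin{proof}
Let $D$ be the set of plaquettes joined to the top of $\sR$ by a path in $\sR$ that avoids $\gamma$. The event $\{\Gamma=\gamma\}$ is determined by the edges on or below $\gamma$, and these have no endpoint in $D$. By Lemma~\ref{lem:fkg}(b) and the Markov property, for $f\ge0$ supported in $D$,
\begin{equation}\label{e:lowest}
\E_r[\nu(f)\,|\,\Gamma=\gamma]\ge\big\langle u[\gamma,\sR^c],f\big\rangle\;.
\end{equation}

Tile $\sR$ by dyadic squares of side $w$. Let $\mathcal D$ consist of the tiles joined to the top by a chain of side-adjacent tiles that contain no plaquette of $\gamma$. These tiles lie in $D$. The set $\mathcal D$ contains the top row and does not meet the bottom row. Its boundary therefore contains a curve from the left side to the right side of $\sR$, each segment of which separates a tile of $\mathcal D$ from a tile meeting $\gamma$. The points $z\in\Z^2$ for which $z+[-\frac12,\frac12]^2$ meets this curve contain a self-avoiding path from abscissa $4$ to abscissa $\ell-4$ that stays between these abscissas. This is our path $(z_i)$, and $\Omega_{z_i}\subset\sR$ for all $i$.

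Fix a good $z=z_i$. The curve crosses the annulus between $z+[-\frac12,\frac12]^2$ and $z+[-\frac32,\frac32]^2$. So we can choose $1/4w$ distinct tiles $\Delta\in\mathcal D$ along this part of the curve, each adjacent to a tile that meets $\gamma$. Let $f$ be the average of the $\upsilon_\Delta$. It is supported in $D\cap B_z$, and $f\le4/w$.

For each chosen $\Delta$, follow $\gamma$ from the adjacent tile until it has met $w/\e$ different columns or $w/\e$ different rows of plaquettes. Select one plaquette of this piece in each of those columns or rows. Let $\gamma'\subset\gamma\cap B_z$ be the set of all selected plaquettes, and let $\sigma$ be the average over $\Delta$ of the uniform densities on the selections.

A dyadic square of side $\delta\le w$ meets a bounded number of the pieces, and each of them gives it mass at most $4w\cdot\delta/w$. So \eqref{e:frostman} applies to $\sigma$ with an absolute constant $T$. Moreover $f-\sigma_{k_0}$ is obtained by moving masses $4w$ by a bounded number of tiles, so \eqref{e:convex} applies to it with an absolute constant. Thus
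\begin{equation}\label{e:small}
Q_z(f-\sigma)\le Cw^{1/4}\le c_0/4\;,
\end{equation}
where $C$ is absolute and the last inequality is our condition on $k_0$.

By Lemma~\ref{lem:fkg}(c), the right side of \eqref{e:lowest} is at least $U:=\langle u[\gamma',\Omega_z^c],f\rangle$. Let $\hat\P$ be $\P^z_r$ conditioned on $h$ being constant on $\gamma'$, and call this constant $\zeta$. Then $h(\sigma)=\zeta$. Lemma~\ref{lem:ginibre}(a), applied to the subgroups $\{h=0\text{ on }B_z\cup\Omega_z^c\}\subset\{h=0\text{ on }\gamma'\cup\Omega_z^c\}$ and to the cosets of $k\one_{B_z}$, gives $\hat\P(\zeta\ne0)\ge\kappa_z\hat\P(\zeta=0)$. Hence $\hat\P(\zeta\ne0)\ge c_0$.

By Lemma~\ref{lem:fkg}(d) and symmetry, $|\hat\E[h(f)-\zeta\,|\,\zeta=k]|\ge1-U$ for every $k\ne0$. With Lemma~\ref{lem:ginibre}(b) we obtain
\[
c_0\,(1-U)_+^2\le\hat\E\big(h(f)-\zeta\big)^2\le Q_z(f-\sigma)\le c_0/4\;.
\]
So $U\ge1/2$. Since $f\le(4/w)\one_{B_z}$, the proposition follows.
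\end{proof}

\subsection{A long cluster cannot be hidden}

The number $\eta$ is small, so a union bound over the paths $(z_i)$ would fail. The following lemma replaces these paths by a much smaller family of thin tubes. It expresses that a Lipschitz curve is nearly linear on some scale.

\begin{lemma}\label{lem:trail}
There is an absolute constant $C$ such that the following holds. Let $b\ge2$ be an integer, $K=4b^2$, $n\ge b^K$ and $z\in\Z^2$. For each $s\in\{1,b,\dots,b^{K-1}\}$ there is a family $\mathcal T(z,n,s)$ of at most $\exp\big(C\frac{n\log b}{bs}\big)$ subsets of $\Z^2$, each with at most $Cns$ points, with this property. For every nearest neighbor path $z=z_1,\dots,z_n$ there are $s$ and $N\in\mathcal T(z,n,s)$ such that $z_i\in N$ for at least $3n/4$ indices $i$.
\end{lemma}

\begin{proof}
Put $z_0=z_1$, and extend the path by a constant up to a time $n'\le2n$ divisible by $b^K$. Let $v_i=z_i-z_{i-1}$, and let $v^{(s)}$ be the average of $v$ over consecutive blocks of length $s$. The differences $v^{(s)}-v^{(bs)}$ are orthogonal in $\ell^2$, and $\sum|v_i|^2\le n$. So for one of the $K$ values of $s$,
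\[
\sum_i|v^{(s)}_i-v_i^{(bs)}|^2\le n/K\;.
\]
Call a block of length $bs$ straight if the sum of $|v^{(s)}_i-v^{(bs)}_i|$ over it is at most $s$. By Cauchy--Schwarz, any other block contributes at least $bs/b^2$ to the last sum. These other blocks thus have total length at most $nb^2/K=n/4$. On a straight block the path stays within $2s$ of its chord.

Round the endpoints of all blocks to $z+s\Z^2$, and let $N$ be the set of lattice points within $3s$ of the resulting polygon. The polygon has at most $2n/bs$ sides, each of length $O(bs)$ and each with $O(b^2)$ possible increments. This gives both bounds.
\end{proof}

\begin{proposition}\label{prop:crossing}
There are $c,C>0$ such that $\P(\sR'\text{ has an open crossing})\le Ce^{-c\ell}$.
\end{proposition}

\begin{proof}
By \eqref{e:peierls}, outside an event of probability $C\ell^2\sum_{n\ge\ell/2}8^n100^{-n}$, every self-avoiding path of $n\ge\ell/2$ points in $\Z^2\cap\sR$ has at least $n/2$ good points. Fix such an $r$. We choose $b$ below, depending only on $\eta$ and $\lambda$, and we may assume that $\ell\ge2b^K$.

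To each crossing $\gamma$ we attach the path of Proposition~\ref{prop:mass}, and then the label $(z_1,n,s,N)$ given by Lemma~\ref{lem:trail}. For a fixed label, let $\mathcal A$ be the event that $\Gamma$ exists and has this label. Let $g$ be $t$ times the indicator of $\sR\cap\bigcup_{z\in N}B_z$, with $t>0$, so that $\|g\|^2\le Ct^2ns$. The set $N$ contains at least $n/4$ good points of the path, and each plaquette lies in $16$ of the boxes $B_z$. Hence
\[
\E_r[\nu(g)\,|\,\mathcal A]\ge t\eta n/64\;.
\]
By Lemma~\ref{lem:fkg}(a), $\E_r[e^{h(g)}\,|\,|h|,\omega]$ is a product of hyperbolic cosines over the clusters. On $\mathcal A$ it is therefore at least $\frac12e^{\nu(g)}$. Jensen's inequality and \eqref{e:subgauss} give
\[
\P_r(\mathcal A)\,e^{t\eta n/64}\le\E_r\big[\one_{\mathcal A}e^{\nu(g)}\big]\le2\exp\big(Ct^2ns/\lambda^2\big)\;.
\]
Optimizing over $t$, we find $\P_r(\mathcal A)\le2\exp(-c_1\eta^2\lambda^2n/s)$ with an absolute constant $c_1>0$.

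Now choose $b$ so large that $Cb^{-1}\log b\le c_1\eta^2\lambda^2/2$, with $C$ as in Lemma~\ref{lem:trail}. The sum over all labels is then at most
\[
C\ell^2K\sum_{n\ge\ell/2}\exp\big(-c_1\eta^2\lambda^2n/2b^K\big)\;,
\]
which decays exponentially in $\ell$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We replace $f$ and $g$ by their plaquette averages, whose supports are still disjoint. By \eqref{e:duality},
\begin{align*}
\E[F(f)F(g)\,|\,r]&=-\lambda^2\,\E_r[h(f)h(g)]\;,\\
\E[\sin F(f)\sin F(g)\,|\,r]&=-e^{-(\|f\|^2+\|g\|^2)/2}\,\E_r[\sinh\lambda h(f)\,\sinh\lambda h(g)]\;.
\end{align*}
Let $\mathcal C$ be the event that some cluster meets both supports. Outside $\mathcal C$, flipping all clusters that meet the support of $f$ reverses $h(f)$ and preserves $h(g)$. By Lemma~\ref{lem:fkg}(a), only $\mathcal C$ contributes to the two expectations.

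Let $d$ be large and $\ell=\lfloor d/10\rfloor$. On $\mathcal C$, one of $O(\varrho^2)$ integer translates and quarter turns of $\sR'$ has an open crossing. So $\P(\mathcal C)\le C\varrho^2e^{-2md}$ for some $m>0$, by Proposition~\ref{prop:crossing}. For bounded $d$ this is trivial. By \eqref{e:subgauss}, the $L^4$ norms of $\lambda h(f)$ and $\sinh\lambda h(f)$ are at most $C\|f\|$ and $e^{2\|f\|^2}$. H\"older's inequality gives \eqref{e:main1} and \eqref{e:main2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:gap}]
By \eqref{e:duality} and \eqref{e:subgauss}, $\E F(f)^{2n}\le C_n\|f\|^{2n}$. Under $\P_0$, the $H^{-2}(\Omega_0)$ norm of each Wick power has bounded moments of all orders. Proposition~\ref{prop:transfer} with $|S|=1$ transfers this to $\P$. Together with translation invariance, these bounds give tightness. Invariance under charge conjugation and under dyadic translations passes to the limit, and the latter extends to all translations by continuity. So does reflection positivity, where $F$ changes sign under a reflection. This gives the Hilbert space and the semigroup $e^{-tH}$.

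Consider the functions $e^{iF(f)}\Psi$, where $f$ is smooth with compact support at positive times and $\Psi$ is a bounded continuous function of finitely many Wick powers tested against such functions. They span a dense subspace. The vectors $v$ represented by $\Psi\sin F(f)$ therefore span a dense subspace of $\mathfrak H_{\rm odd}$. Passing to the limit in \eqref{e:main2} gives $\langle v,e^{-tH}v\rangle\le C_ve^{-mt}$ for large $t$. So the spectral measure of $v$ is supported in $[m,\infty)$, and $H\ge m$ on $\mathfrak H_{\rm odd}$.

It remains to show that $\mathfrak H_{\rm odd}\ne\{0\}$. Divide $B_0$ into $n$ congruent strips orthogonal to the time axis, where $n$ is a power of two. Let $f_1,\dots,f_n$ be the uniform probability densities on the strips. Suppose that the origin is good, which has probability at least $1/2$. Conditioning $h$ to be constant on $B_0$ and using Lemma~\ref{lem:ginibre}(b), we see that $Q_0(\frac1n\sum f_i)\ge c_0$. Each $f_i$ satisfies the hypothesis of \eqref{e:frostman} with $T=1$. With \eqref{e:subgauss} applied to its average at scale $w$, this gives $Q_0(f_i)\le C$ independently of $n$. Fix $n$ with $3C/n\le c_0/2$. Then
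\[
\sum_{|i-k|\ge2}\E^0_r[h(f_i)h(f_k)]\ge c_0n^2/2\;.
\]
By Lemma~\ref{lem:fkg}(c), each term can only increase when $\E_r^0$ is replaced by $\E_r$, and it is nonnegative for every $r$. Averaging over $r$ gives
\[
\sum_{|i-k|\ge2}\E[F(f_i)F(f_k)]\le-\lambda^2c_0n^2/4\;.
\]
This passes to the limit by the moment bounds. In the limit, therefore, $\E[F(f_i)F(f_k)]\ne0$ for two test functions that are separated in time. After a translation, this is a non-zero scalar product of two odd vectors.
\end{proof}

\section{Discussions}

The remarks in this section are informal.

\subsection{The even sector}
The potential enters the proof only through Proposition~\ref{prop:transfer}. Everything after that holds for an arbitrary environment in which bad boxes are sparse. This is why the argument is insensitive to phase transitions of $|\Phi|^2$. Our result suggests that the gauge field and the phase of $\Phi$ induce only a short range interaction for $|\Phi|$. We expect that the full theory has a mass gap for almost every value of the linear coefficient of $P$, and it would be interesting to deduce from this an ergodic theorem for the dynamic of \cite{Shen,BC} on the whole plane.

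\subsection{Other dimensions and gauge groups}
Two dimensions are used in an essential way in Proposition~\ref{prop:crossing}. On a scale $s$, the gain from a trail of length $n$ is of order $n/s^{d-1}$ in dimension $d$, while its entropy is of order $n/s$. The two are comparable only for $d=2$, and Lemma~\ref{lem:trail} decides the comparison. In three dimensions the conclusion is expected to fail, because there should be a Coulomb phase. For non-Abelian groups in two dimensions, where the measure on the torus is now available \cite{BCHZ}, the electric field takes values in representations, and we do not know a substitute for its sign clusters.

\begin{thebibliography}{99}\small

\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).

\bibitem{AHPS} M.~Aizenman, M.~Harel, R.~Peled and J.~Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

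\bibitem{ACHZ} E.~Arias-Castro, E.~Cand\`es, H.~Helgason and O.~Zeitouni. Searching for a trail of evidence in a maze. \emph{Ann. Statist.} 36 (2008).

\bibitem{Balaban} T.~Ba{\l}aban. $(\mathrm{Higgs})_{2,3}$ quantum fields in a finite volume I--III. \emph{Comm. Math. Phys.} 85 (1982), 86 (1982), 88 (1983).

\bibitem{BBIJ} T.~Ba{\l}aban, D.~Brydges, J.~Imbrie and A.~Jaffe. The mass gap for Higgs models on a unit lattice. \emph{Ann. Physics} 158 (1984).

\bibitem{BIJ} T.~Ba{\l}aban, J.~Imbrie and A.~Jaffe. Effective action and cluster properties of the abelian Higgs model. \emph{Comm. Math. Phys.} 114 (1988).

\bibitem{BCCKM} N.~Barashkov, A.~Chandra, I.~Chevyrev, A.~Koller and A.~Mohamed. A variational approach for the 2D Abelian Yang--Mills--Higgs measure. arXiv:2609.21972.

\bibitem{BHM} I.~Benjamini, O.~H\"aggstr\"om and E.~Mossel. On random graph homomorphisms into $\Z$. \emph{J. Combin. Theory Ser. B} 78 (2000).

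\bibitem{BP} N.~Berger and Y.~Peres. Detecting the trail of a random walker in a random scenery. \emph{Electron. J. Probab.} 18 (2013).

\bibitem{BC} B.~Bringmann and S.~Cao. Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions. arXiv:2403.16878.

\bibitem{BCHZ} B.~Bringmann, S.~Cao, M.~Hairer and W.~Zhao. Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation. arXiv:2611.03640.

\bibitem{BCL} T.~van de Brug, F.~Camia and M.~Lis. Random walk loop soups and conformal loop ensembles. \emph{Probab. Theory Related Fields} 166 (2016).

\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich and E.~Seiler. On the construction of quantized gauge fields I--III. \emph{Ann. Physics} 121 (1979); \emph{Comm. Math. Phys.} 71 (1980), 79 (1981).

\bibitem{CC} A.~Chandra and I.~Chevyrev. Gauge field marginal of an Abelian Higgs model. \emph{Comm. Math. Phys.} 405 (2024).

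\bibitem{CZ} Shirshendu Chatterjee and O.~Zeitouni. Thresholds for detecting an anomalous path from noisy environments. \emph{Ann. Appl. Probab.} 28 (2018).

\bibitem{Chatterjee} Sourav Chatterjee. A scaling limit of $SU(2)$ lattice Yang--Mills--Higgs theory. arXiv:2401.10507.

\bibitem{CY} Sourav Chatterjee and O.~Yakir. Correlation decay for $U(1)$ lattice Higgs theory: the case of small mass. arXiv:2509.19176.

\bibitem{Chayes} L.~Chayes. Discontinuity of the spin-wave stiffness for the two-dimensional XY model. \emph{Comm. Math. Phys.} 197 (1998).

\bibitem{Coleman} S.~Coleman. \emph{Aspects of Symmetry}. Cambridge University Press, 1985.

\bibitem{ES} M.~Einhorn and R.~Savit. Topological excitations in the Abelian Higgs model. \emph{Phys. Rev. D} 17 (1978).

\bibitem{EL} D.~van Engelenburg and M.~Lis. On the duality between height functions and continuous spin models. arXiv:2303.08596.

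\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~Lieb and B.~Simon. Phase transitions and reflection positivity I. \emph{Comm. Math. Phys.} 62 (1978).

\bibitem{Ginibre} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16 (1970).

\bibitem{HW} P.~Hartman and G.~Watson. ``Normal'' distribution functions on spheres and the modified Bessel functions. \emph{Ann. Probab.} 2 (1974).

\bibitem{He} Z.~He. An FBSDE approach to the two-dimensional Abelian--Higgs model. arXiv:2611.16875.

\bibitem{King} C.~King. The $U(1)$ Higgs model I, II. \emph{Comm. Math. Phys.} 102 (1986), 103 (1986).

\bibitem{Lammers} P.~Lammers. A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.

\bibitem{LO} P.~Lammers and S.~Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. arXiv:2101.05139.

\bibitem{LTF} G.~Lawler and J.~Trujillo Ferreras. Random walk loop soup. \emph{Trans. Amer. Math. Soc.} 359 (2007).

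\bibitem{LeJan} Y.~Le Jan. \emph{Markov Paths, Loops and Fields}. Lecture Notes in Mathematics 2026, Springer, 2011.

\bibitem{Lupu} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).

\bibitem{MMP} A.~Messager, S.~Miracle-Sol\'e and C.~Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Comm. Math. Phys.} 58 (1978).

\bibitem{OS} K.~Osterwalder and E.~Seiler. Gauge field theories on a lattice. \emph{Ann. Physics} 110 (1978).

\bibitem{RYZ} F.~Rajasekaran, O.~Yakir and Y.~Zhou. Gaussian limits of lattice Higgs models with complete symmetry breaking. arXiv:2603.24555.

\bibitem{RSD} O.~Regev and N.~Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017).

\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176 (2012).

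\bibitem{Shen} H.~Shen. Stochastic quantization of an Abelian gauge theory. \emph{Comm. Math. Phys.} 384 (2021); arXiv:1801.04596.

\bibitem{SimonPphi} B.~Simon. \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}. Princeton University Press, 1974.

\bibitem{SimonTrace} B.~Simon. \emph{Trace Ideals and Their Applications}, second edition. American Mathematical Society, 2005.

\end{thebibliography}

\end{document}
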